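\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\ii{\mathrm i}
\def\e{\varepsilon}
\def\la{\lessapprox}
\def\ga{\gtrapprox}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\div{\operatorname{div}}

\begin{document}

\title[Non-uniqueness for the semigeostrophic equations]{Non-uniqueness of weak solutions\\ to the semigeostrophic equations:\\ the 2-dimensional periodic case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Cauchy problem for the unforced semigeostrophic equations on the 2-dimensional torus can have more than one weak solution, both in dual and in physical variables. The initial dual density is continuous, smooth outside one point, and arbitrarily close to $1$. Thus Yudovich's theorem has no semigeostrophic analogue. This answers a question of Ambrosio, Colombo, De Philippis and Figalli.
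\end{abstract}

\maketitle

\section{Introduction}

The semigeostrophic equations model rotation-dominated atmospheric flows. On $\T^2$, with $J$ the rotation by $\pi/2$, they read
\begin{equation}\label{SG}
\partial_tJ\nabla p_t+J\nabla^2p_t\,u_t+\nabla p_t+Ju_t=0,\qquad \nabla\cdot u_t=0 .
\end{equation}
One requires $p_t+|\cdot|^2/2$ to be convex. Its conjugate $\psi_t$ then formally solves the \emph{dual problem}
\begin{equation}\label{dual}
\partial_t\rho_t+\nabla\cdot(U_t\rho_t)=0,\qquad U_t=J(Id-\nabla\psi_t),\qquad \det\nabla^2\psi_t=\rho_t ,
\end{equation}
with $\psi_t$ convex and $\psi_t-|\cdot|^2/2$ periodic.

\begin{definition}
A \emph{weak solution} of \eqref{dual} is a weakly continuous curve of probability densities, bounded away from $0$ and $\infty$, which solves the continuity equation in distributions. The potential $\psi_t$ is the Alexandrov solution of the last equation.
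\end{definition}

Global weak solutions were constructed by Benamou and Brenier \cite{BB}. Ambrosio, Colombo, De Philippis and Figalli \cite{ACDF} proved that they induce distributional (``weak Eulerian'') solutions of \eqref{SG}. The first open problem in \cite[Section 6]{ACDF} is uniqueness, for either system. Loeper \cite{Lo} proved it among H\"older continuous densities, and Feldman and Tudorascu \cite{FT} obtained weak-strong uniqueness under a uniform convexity assumption.

For $\rho$ close to $1$, linearizing the determinant turns \eqref{dual} into the 2-d Euler equations, for which bounded vorticity gives uniqueness \cite{Y}. One could therefore expect uniqueness at least for nearly constant densities. Our main result says that this is false.

\begin{theorem}\label{main}
For all $\e,T_*>0$ there is a probability density $\rho_0\in C(\T^2)\cap C^\infty(\T^2\setminus\{0\})$, with $|\rho_0-1|\le\e$, from which start two global weak solutions of \eqref{dual} that do not coincide on $[0,T_*]$. They induce two different weak Eulerian solutions of \eqref{SG} with the same initial pressure.
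\end{theorem}

The datum has two parts. The first is a sequence of thin \emph{layers} accumulating at the origin. The Hessian of $\psi$ at one scale determines the Hessian at the next through a map of the hyperbolic plane, and we arrange these maps into a horseshoe. A slow drift at the largest scale is then converted into short \emph{pulses} of strong shear near the origin, at times accumulating at $t=0$. This effect is absent when the determinant is linearized.

The second part is a sequence of weak \emph{wave packets}. The $j$-th pulse turns the crests of the $j$-th packet to the vertical. The packet then generates an oscillating velocity, which scrambles the next, larger packet. A scrambled packet generates almost nothing, and leaves the next one intact. So the even packets act in one solution, and the odd ones in the other.

Several ingredients have precedents. Cascades from small to large scales, with a seed that disappears in the limit, were used by Choi \cite{Ch}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{HQSZ} for the unforced Euler equations, after Vishik's work on the forced case \cite{V}. There, the fast time scales come from unbounded vorticity. Degenerating Hessians with pinched determinant go back to Wang \cite{W}. The partial Legendre transform is classical (see \cite{GP}), the horseshoe is Smale's \cite{Sm}, and the interaction of packets is modelled on plasma echoes \cite{GOM}.

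In Section \ref{s:BS} we derive an exact Biot--Savart law. Section \ref{s:model} describes the horseshoe and Section \ref{s:data} the initial data. We study the layers in Section \ref{s:layers} and the packets in Section \ref{s:packets}. Theorem \ref{main} is proved in Section \ref{s:proof}, and Section \ref{s:open} lists some open problems. The Appendix contains an approximation lemma.

\section{Optimal maps on the torus and a Biot--Savart law}\label{s:BS}

We use the following known facts.

\begin{theorem}\label{known}
Consider probability densities on $\T^2$ with values in a fixed compact subinterval of $(0,\infty)$.
\begin{enumerate}
\item[(i)] {\rm(\cite{Cor}, \cite[Section 2]{ACDF})} The potential $\psi$ is unique up to a constant, strictly convex, and uniformly $C^{1,\beta}$ for some $\beta>0$. Weak convergence of $\rho$ implies uniform convergence of $\nabla\psi$. Smooth densities have smooth potentials, with Schauder estimates.
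\item[(ii)] {\rm(\cite{BB,Lo})} Every such datum has a global weak solution with the same bounds. These solutions form a compact set for weak convergence, locally uniform in time.
\item[(iii)] {\rm(\cite{A})} Each solution is transported by the unique measure-preserving regular Lagrangian flow of $U$. If solutions converge, their flows converge in $L^1$, locally uniformly in time.
\item[(iv)] {\rm(\cite[Proposition 3.3 and Section 4]{ACDF})} Each solution induces a weak Eulerian solution of \eqref{SG}, with $p_t=\psi_t^*-|\cdot|^2/2$.
\end{enumerate}
\end{theorem}

From now on $(x,y)$ are the dual coordinates, $\omega=\rho-1$, and $|\omega|\le\e$ with $\e$ small. Put $\xi=\psi_x$ and $q=\psi_y$, so that $U=(q-y,\,x-\xi)$. The map $Z(x,y)=x+\ii q$ is a homeomorphism of the plane. Define $f$ by
\[
f\circ Z=\xi+\ii y .
\]
We also regard $y=\Im f$ as a function of $z=x+\ii q$. For a disc $B$, let $\alpha(B)$ be the mean of $\partial f$ on $B$, and let $a(B)=\Re\alpha(B)$. The right half-plane carries its hyperbolic metric.

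\begin{lemma}\label{QA}
We have $f\in W^{1,4}_{\rm loc}$, $y_q>0$ a.e., $Z_\sharp(dx\,dy)=y_q\,dx\,dq$, and
\begin{equation}\label{dbar}
2\bar\partial f=Z_\sharp(\omega\,dx\,dy).
\end{equation}
For every disc $B$ of radius $r$, with $\alpha=\alpha(B)$ and $a=a(B)$, we have $a>0$ and
\begin{equation}\label{affine}
r^{-1/2}\|\nabla(f-\alpha z)\|_{L^4(B)}+r^{-1}\operatorname{osc}_B(f-\alpha z)\le C\e a .
\end{equation}
If $B'\subset 2B$ has radius $r'\le r$, the hyperbolic distance between $\alpha(B')$ and $\alpha$ is at most $C\e(1+\log(r/r'))$. Finally, the increments between two points of $B$ satisfy
\begin{equation}\label{holder}
C^{-1}\Big(\frac{|\Delta z|}{r}\Big)^{C\e}\le\frac{|\Delta x|+|\Delta y-\Im\alpha\,\Delta x|/a}{|\Delta z|}\le C\Big(\frac{r}{|\Delta z|}\Big)^{C\e}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\rho$ be smooth. In the variables $(x,q)$ we have $y_q=1/\psi_{yy}$, $\xi_x=\rho y_q$ and $\xi_q=-y_x$. This gives \eqref{dbar} and $a>0$.

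Let $M$ be the supremum over all discs of the first term in \eqref{affine}, divided by $a$. Fix a large $A$. If $M$ is small, then $a(AB)\le2a(B)$. On $AB$, split $f-\alpha(AB)z$ into the Cauchy transform of $\omega y_q1_{AB}$ and a holomorphic function. The Calder\'on--Zygmund and Cauchy estimates give $M\le CM/A+C_A\e$, hence $M\le C\e$. Since $M$ is continuous along the densities $1+s\omega$, $0\le s\le 1$, and vanishes at $s=0$, this bound always holds. Morrey's inequality completes \eqref{affine}.

Comparing discs of comparable size along a chain gives the distance bound. Applying \eqref{affine} to the disc having the two points as a diameter then gives \eqref{holder}. General densities are obtained by approximation. By \eqref{affine}, the set $\{y_q=0\}$ has no density points.
\end{proof}

For a compactly supported function $w$, with $|w|\le g\le1$, set
\[
\mathcal Cw(z)=\frac1{2\pi}\int\frac{w(x',y')}{z-Z(x',y')}\,dx'dy' .
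\]
Suppose $Z_\sharp\omega$ is supported near $0$, modulo periods. Then on $\{|z|<1/8\}$
\begin{equation}\label{BS}
f=z+\mathcal C\omega+\mathcal R ,
\end{equation}
where $\mathcal R$ is holomorphic. Up to a constant, $\mathcal R$ depends linearly on $\mathcal C\omega$ and is bounded by $C\sup_{|z|\ge1/5}|\mathcal C\omega|$. To see this, subtract a cut-off of $\mathcal C\omega$ from the periodic function $f-z$.

\begin{lemma}\label{xray}
Consider subsets of a unit disc. If the vertical sections of $\operatorname{supp}w$ have length at most $h\le1/2$, then $|\mathcal Cw|\le Cgh|\log h|$. If the vertical sections of a set $E$ have length at most $|E|/W$, then for $0<r<1/2$
\[
\frac1{|E|}\int_E|\mathcal Cw\circ Z|\le C\frac{\|w\|_{L^1}}W|\log r|+Cr^{1/2}.
\]
\end{lemma}

\begin{proof}
The region $|z-Z|<r$ contributes at most $Cgr^{1/2}$, since $y_q\in L^4$. Elsewhere $|z-Z|\ge\max(|x-x'|,r)$. Integrate this bound, taking $r=h^2$ for the first claim.
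\end{proof}

\section{A horseshoe in the hyperbolic plane}\label{s:model}

Write $\mu=v+\ii s$, with $v>0$ and $|\mu|\le10$. A \emph{profile} is a real function $\Omega\in C_c^\infty((1,2)\times(-10^{-2},10^{-2}))$ with zero mean and $\|\Omega\|_{C^2}\le1$. Set
\[
X_\Omega(\mu)=\frac{v^2}{2\pi}\int\frac{\Omega(x,y)}{(x+\ii\bar\mu y)^2}\,dx\,dy .
\]
A \emph{step} of amplitude $g$ is a map $\Psi(\mu)=e^{-\iota g}(\mu+gX_\Omega(\mu))$, with $\iota\in\{0,1\}$.

Let $\mathcal H$ be smooth up to $v=0$, with $\mathcal H_v=0$ there; it may depend on time. Its Hamiltonian field is $X_{\mathcal H}=v^2(-\mathcal H_s+\ii\mathcal H_v)$. A \emph{block} is the time-one map $\mathsf B$ of a field $X_{\mathcal H}-\iota\mu$ that vanishes at $\mu=1$. We only use it along trajectories contained in $\{|\mu|\le8\}$. The next lemma is proved in the Appendix.

\begin{lemma}\label{approx}
Given a block and $\nu>0$, there is a finite concatenation of flows of fields $X_\Omega$ and $-\mu$, the latter for total time $\iota$, whose end map $\mathsf B'$ fixes $1$ and satisfies
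\[
|\mathsf B'-\mathsf B|+v|D\mathsf B'-D\mathsf B|\le\nu v^2 .
\]
Its trajectories stay within hyperbolic distance $1/100$ of those of the block.
\end{lemma}

Cutting these flows into steps of amplitude between $g/2$ and $g$, we obtain a \emph{realization} of $\mathsf B$ with accuracy $\nu$ and amplitude $g$. The amplitude is always chosen after the flows, as small as needed. A \emph{$\nu$-orbit} of a sequence of blocks $\mathsf B_k$ is a sequence such that $\mu^{k+1}$ has hyperbolic distance at most $C\nu v^k+o_k$ from $\mathsf B_k(\mu^k)$, where $\sum o_k\le\nu$.

Fix a small absolute $\delta>0$, and put
\[
\mathcal Q=\{|s|,|v-1|\le\delta/8\},\qquad \mathcal N=\{|s|\le2\delta,\ v\le1+2\delta\}.
\]

\smallskip\noindent\emph{The saddle $\mathsf T$.} Take $\iota=0$. Let $\mathcal H_0=s(1-v^2)$ on $\{|s|\le1,\ v\le2\}$ and $\mathcal H_0=s-3$ on $\{|s-3|\le1/2,\ v\le2\}$. Extend it so that the level curves $|\mathcal H_0|\le\delta$ join the tops of the two rectangles by regular arches in $\{v\ge2,\ |\mu|\le6\}$. In the first rectangle
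\[
\dot v=v^2(v^2-1),\qquad \dot s=-2v^3s ,
\]
so $D\mathsf T(1)=\operatorname{diag}(e^2,e^{-2})$. For small $\nu$ we have:
\begin{enumerate}
\item[(T)] A $\nu$-orbit starting in $\mathcal N$ stays in $\{|\mu|\le7\}$ and has $v^k\ge c\min(v^0,1/k)$. If $|v^k-1|\ge\delta/16$, then $v\le1/2$ from index $k+C$ on.
\end{enumerate}
Indeed, such a point reaches the bottom of one of the rectangles in bounded time. There $1/v$ increases by about $1$ per block, so the errors in $s$ are summable.

\smallskip\noindent\emph{The contraction $\mathsf C$.} Let $\chi_0$ be a radial nonincreasing cut-off, supported in $B_\delta(1)$, with $\{\chi_0=1\}=\overline{B_{\delta/4}(1)}$. Take $\iota=1$ and $\mathcal H=\chi_0(\eta\mathcal H_0-s/v)$, with $\eta>0$ small. Since $X_{s/v}=-\mu$, the field is $\eta X_{\mathcal H_0}$ near $\mathcal Q$, and it is $-\mu$ outside $B_\delta(1)$. Given $N$, for small $\eta$ and $\nu\ll\eta$ we have:
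\begin{enumerate}
\item[(C)] A $\nu$-orbit enters $\mathcal N$ after at most $C$ blocks and stays there. In $\{v\le1-\delta/16\}$, $v$ decreases. The product of the hyperbolic norms of $D\mathsf C$ along $k$ blocks is at most $C_Ne^{k/N}$.
\end{enumerate}
The first claim is clear. The second follows from
\[
-\dot v=v(1-\chi_0-s\partial_s\chi_0)+\eta v^2(1-v^2)(\chi_0+s\partial_s\chi_0).
\]
For the third, let $b\ge0$ be the first term on the right. It vanishes only on $\overline{B_{\delta/4}(1)}$. For $\eta=0$, the hyperbolic stretching rate vanishes there and outside $B_\delta(1)$. It is therefore at most $1/(2N)+C_Nb$. Along the orbit $\int b\le C+Ck(\eta+\nu)$, and the claim follows.

\smallskip\noindent\emph{The fold $\mathsf F$.} Let $K$ be even. A Hamiltonian isotopy supported in $B_\delta(1)\setminus B_{\delta/4}(1)$ can push $K/2$ thin fingers of the segment $(0,1]$ through the strip $\{|v-1|\le\delta/6\}$. We choose it so that the image of the segment meets the strip in its initial piece and in $K$ disjoint crossings, on each of which $s$ is constant. Its end map is $\mathsf F$, with $\iota=0$.

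\smallskip\noindent\emph{Stages.} For each large $N$, choose $\eta\le N^{-2}$ as in (C). Choose \emph{coarse} realizations of $\mathsf T$ and $\mathsf C$ with accuracy $\nu\ll\eta/N$ and amplitude at most $1/N$. Let $\ell_N$ be the number of steps in one $\mathsf T$ and $N$ copies of $\mathsf C$. Next take
\[
K=2N(\ell_N+\ell_{N+1})
\]
and the corresponding $\mathsf F$. Finally choose a large integer $k_N$ and \emph{fine} realizations of $\mathsf T$ and $\mathsf F$, whose accuracy and amplitude are small in terms of all previous choices.

We write $C_N$ for constants depending on the choices made for indices up to $N+1$. Let $N_n\uparrow\infty$ so slowly that, for all $n\ge n_1$, we have $N_{2n}\le N_n+1$ and the finitely many constants $C_{N_n}$ used below are at most $\log n$. With $N=N_n$ and $K_n=K$, \emph{stage} $n\ge n_1$ consists, in this order, of
\[
k_N\text{ fine }\mathsf T,\qquad\text{one fine }\mathsf F,\qquad n^2\text{ coarse }\mathsf T,\qquad Nn^2\text{ coarse }\mathsf C .
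\]
Before stage $n_1$ we put a \emph{prefix} of $k_0$ blocks, of amplitude $g_p$. Each is the time-one flow of a multiple of a single field $X_\Omega$, which vanishes at $1$ and is close to $v^2(\bar\mu^2-1)$ (see the Appendix). Its differential at $1$ is close to that of $\mathsf T$.

\section{The initial data}\label{s:data}

\subsection{The layers}
Number all the steps by $i\ge1$, with data $\Psi_i,\Omega_i,g_i,\iota_i$. Let $\mu_i^0$ be the position, at the start of step $i$, of the trajectory of $1$ under the concatenated flows. Thus $\mu^0_i=1$ at the entrance of each block.

Add an index $0$, with $\mu_0^0=1$, $\iota_0=0$, amplitude $g_0$, and profile $\Omega_0=\Delta\phi$. Here $\phi$ is a small elongated bump, rotated so that
\begin{equation}\label{drive}
c_*:=-\frac{12\ii}\pi\int z^{-4}(\bar\partial\phi)^2>0 .
\end{equation}
We take $g_0\ll\e c_*$, all $g_i\le g_0$, $g_p\ll c_*g_0^2$, and $L_0\ll g_p$. The integer $k_0$ is chosen large afterwards. Put
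\[
L_i=10^{-6i}L_0,\qquad\kappa_i=\exp\Big(-\sum_{l<i}\iota_lg_l\Big),\qquad h_i=\kappa_iL_i,
\]
and
\[
Z_i^\mu(x,y)=\frac\mu v\Big(x+\frac{\ii\bar\mu y}{\kappa_i}\Big).
\]
This is the inverse of $z\mapsto(\Re z,\Im(\kappa_iz/\mu))$. For a nonnegative sequence we write $b_i^*=\sup_l2^{-|i-l|}b_l$.

Let $\sigma_i$ be the image of $g_i\Omega_i(x/L_i,y/h_i)\,dx\,dy$ under $Z_i^\mu$. Then
\begin{equation}\label{increment}
-\frac1{2\pi}\int z^{-2}\,d\sigma_i=-\kappa_ig_i\,\mu^{-2}X_{\Omega_i}(\mu).
\end{equation}
Take $\mu=\mu_i^0$. For $i\ge1$, add to $\Omega_i$ a combination of two fixed profiles, with coefficients $O(g_i)$, so that \eqref{increment} equals $\kappa_{i+1}/\mu_{i+1}^0-\kappa_i/\mu_i^0$ exactly. Solve $\Delta u=\sum\sigma_i$ on the torus and set $f=z+2\partial u$. The Cauchy transform of $\sigma_0$ vanishes near $0$. So a similar correction of $\Omega_0$, of size $O(L_0^2)$, compensates $\mathcal R$ and gives
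\[
\alpha(B_{100L_i})=\kappa_i/\mu_i^0\qquad\text{for all }i\ge1 .
\]
On $\{100L_{i+1}\le|z|\le100L_i\}$, summing the Schauder and Cauchy estimates gives
\[
|\nabla(f-\kappa_iz/\mu_i^0)|+L_i|\nabla^2f|\le Cg_i^*\kappa_i .
\]
Hence $y_q>0$ off the origin. The Legendre transform in $q$ of $(q^2-x^2)/2-u$ is thus a convex $C^1$ potential $\bar\psi$, with density $1+\sum\sigma_i/y_q$. Translate so that $z=0$ corresponds to the origin.

We call $\sigma_i/y_q$ the $i$-th \emph{layer}. In the variables $(x/L_i,y/h_i)$ it is $Cg_i$-Lipschitz, equals $g_i\Omega_i+O(g_ig_i^*)$, and is supported in $[1,2]\times[-1/50,1/50]$. Since $g_i\to0$, the density is continuous. It is smooth off the origin.

\subsection{Scales of the packets}
Set
\[
\tau_n=e^{-2n^3/3},\qquad\theta_n=\tau_n^{c_0/10},
\]
where $c_0\le10^{-3}$ is the absolute constant of Proposition \ref{matching}. We assume $\e\ll c_0$. Put $\tau(i)=\tau_n$ if step $i$ lies in stage $n$, and $\tau(i)=1$ before stage $n_1$.

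From now on $n\ge n_0$, where $n_0$ is chosen last and large. When $n$ is understood we write $\tau,\theta$. The notation $A\la B$ means $A\le\tau^{-C\e}B$ with $C$ absolute, and $A\approx B$ means $A\la B\la A$. It absorbs factors $e^{C_Nn^2}$.

Let $\kappa_{(n)}$ be the value of $\kappa_i$ at the start of stage $n$. Let $i_n$ be the first index with
\[
\kappa_{i_n}\le\tau_n^{2.1}\theta_n\kappa_{(n)} .
\]
It lies in a stage $n+O(n/N)$, and $n^2\le i_{n+1}-i_n\le C(\ell_N+\ell_{N+1})n^2$.

The packets \emph{of generation} $n$ have indices $j_n\le j<j_{n+1}:=j_n+K_n$, with $j_{n_0}=1$. Packet $j$ has \emph{depth} $i(j)=i_n+j-j_n$. In formulas about it, $L,h,\kappa$ refer to that depth. Put
\[
H_j=h,\qquad D_j=\theta^{0.1}\tau L,\qquad\lambda_{j+1}=nh/\kappa_{(n)} ,
\]
and $\lambda_1=\tau^{2.1}\theta L$. Then $\lambda_j\approx\tau^{2.1}\theta L$ for all $j$. Define masses by $m_{j_n}=\tau_n^{1.1}\theta_n^2L_{i_n}h_{i_n}$, interpolated so that $m_j/m_{j+1}=R_n$ is constant in each generation. Our choice of $K$ gives
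\begin{equation}\label{R}
e^{n^2/K_n}\le R_n\le e^{Cn^2/N_n}.
\end{equation}

\begin{definition}\label{adm}
A datum is \emph{admissible} if its potential is $\bar\psi+\sum_{j\le k}\varphi_j$ for some $k\ge0$, where each $\varphi_j$ is smooth and supported in
\[
\{|x-x_j^0|\le\theta^{0.9}\tau L,\ |y-h|\le\theta^{0.9}h\},\qquad -\tau^{0.9}L\le x_j^0\le-2D_j .
\]
We require the \emph{packet} $\omega_j=\det\nabla^2(\bar\psi+\varphi_j)-\det\nabla^2\bar\psi$ to be bounded by $\tau^{0.09}$ and to be $\tau^{-3}$-Lipschitz in $(x/L,y/h)$.
\end{definition}

\section{The evolution of the layers}\label{s:layers}

Consider any weak solution with admissible datum. Choose an integral curve of the continuous field $U$ starting at the origin, and measure $x,y,\xi,q$ relative to their values on it. We write $F$ for the resulting translate of $f$, so $F(0)=0$.

Before stage $n_1$ set $\beta_i=0$. For the other indices, choose an integral curve starting at $(L_i,0)$, and let $\beta_i(t)$ be the value of $y/x$ on it. The \emph{normalized coordinates} at depth $i$ are $(x/L_i,\hat y/h_i)$, where $\hat y=y-\beta_ix$. Let $Q_i$ be the square $[-3,3]^2$ in these coordinates. Starting from $r_0=100L_0$, define
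\[
\alpha_i=\alpha(B_{r_i}),\qquad a_i=\Re\alpha_i,\qquad\mu_i=\frac{\kappa_i}{\alpha_i-\ii\beta_i},\qquad r_{i+1}=100L_{i+1}\frac{|\mu_i|}{v_i}.
\]
These quantities are continuous in $t$, and $\mu_i(0)=\mu_i^0$ for $i\ge1$. We call $(\mu_i(t))_i$ the \emph{orbit at time $t$}.

Fix a \emph{level} $n$. Let $I$ be the first index with $L_I\le\tau^{0.01}L_{i_{n+1}}$. Note that $I\le n^C$ and $\tau(I)\approx\tau$. Call $i\le I$ \emph{outer} if $\tau(i)\ge\tau^{1-3\e}$, and \emph{inner} otherwise. Throughout this section we work on an interval $[0,T]$, with $T\le\tau^{1-\e}$, and assume:
\begin{enumerate}
\item[(S$_n$)] every packet with $D_j\ge L_I$ stays in $\{x\le-D_j\}$.
\end{enumerate}
This will be verified in Section \ref{s:packets}.

\begin{proposition}[Confinement]\label{conf}
For $t\le T$ and $i\le I$:
\begin{enumerate}
\item[(a)] the normalized coordinates of any integral curve starting in $\frac56Q_i$ change by at most $\tau^{0.05}$;
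\item[(b)] $|\mu_i|\le10$ and $|\mu_i|/v_i\le(i+2)^2$; moreover $|\mu_i(t)-\mu_i(0)|\le\tau^\e$ for outer $i$.
\end{enumerate}
\end{proposition}

We argue by continuity. The next three lemmas assume (a) and (b), and will allow us to improve them. In computing $g_i^*$ we now replace $g_I$ by $\e$.

\begin{lemma}\label{velocity}
Let $V_i=(i+|\log L_0|)^C\tau(i)^{-0.92}$, so that $V_i\le\tau^{-0.93}$. Then
\begin{equation}\label{V}
|F-\alpha_iz|\le V_ih_i\quad\text{on }B_{r_i},
\end{equation}
and the normalized velocity in $Q_i$ is at most $V_i$. For $1\le i<I$,
\begin{equation}\label{C0}
|\mu_{i+1}-\Psi_i(\mu_i)|\le Cg_ig_i^*v_i^2+\tau^{0.04}v_i .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{affine}, $Z=Z_i^{\mu_i}(x,\hat y)+O(\e r_i)$ on $Q_i$. Hence $Z(Q_i)\subset B_{r_i/2}$, and layer $i$ is mapped into $\{r_i/200<|z|<r_i/2\}$. The same holds for a packet of outer depth $i$. The remaining packets meet only the annuli $\mathcal A_i=B_{r_i}\setminus B_{r_{i+1}}$ with $i$ inner, and $B_{r_I}$. In all cases, packets meeting $\mathcal A_i$ have amplitude at most $\min(\tau(i)^{0.08},g_i^2)$.

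Apply Lemma \ref{xray} to each piece of $\omega$. The field of layer $l<I$ is at most $Ch_l|\log h_l|$, and it is holomorphic for $\Re z<L_l/2$. The pieces of depth at least $I$ lie in $Q_I$, and together give at most $Ch_I|\log h_I|$. A packet of generation $k$ gives, modulo a complex affine function on $B_{r_i}$, at most
\[
C\tau_k^{0.09}H_j|\log H_j|\min(1,r_i/D_j)^2 .
\]
Here we used (S$_n$). Since $h_l/h_i\le(L_l/L_i)^{1+\e}$ for $l\le i$, summing shows that $F$ is within $V_ih_i$ of a complex affine function. As $F(0)=0$ and $\alpha_i$ is a boundary integral of $F$, we obtain \eqref{V}.

Write $\kappa_i/\mu_i=a+\ii b$ and $\widetilde F=F-\alpha_iz$. Dropping the index, the equations of motion are
\begin{equation}\label{motion}
\begin{aligned}
\dot x&=(1/a-1)\hat y-(b/a+\beta)x-\Im\widetilde F/a,\\
\dot{\hat y}&=kx+(b/a+\beta)\hat y-\Re(\mu\widetilde F/v),
\end{aligned}
\end{equation}
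with $k=1+\beta^2-\dot\beta-(a^2+b^2)/a$. On the curve defining $\beta_i$ we have $\hat y=0$. This gives $|k|\le V_i\kappa_i$, after increasing the exponent $C$; when $\beta_i\equiv0$ the bound is immediate. The velocity bound follows.

We next record an expansion. Fix $I'\le I$. Let $F_l$ be the Cauchy transform of the part of $Z_\sharp\omega$ in $\mathcal A_l$ for $l<I'$, and in $B_{r_{I'}}$ for $l=I'$. For a linear combination $\Phi$ of maps $F$, define $\Phi_l$ and $\alpha_i[\Phi]$ by linearity, with fixed radii, and put
\[
\|\Phi\|_l=\frac{\|\Phi_l\|_{L^2(B_{2r_l})}}{a_lr_l^2}+\frac{|\Phi_l(0)|}{a_lr_l}.
\]
In \eqref{BS}, expand $\mathcal R$ and the $\Phi_l$ with $l<i$ at $0$, and use the decay at infinity of the others. Since $a_{l+1}/a_l=1+O(\e)$, we get
\begin{equation}\label{expansion}
\|\Phi-\alpha_i[\Phi]z\|_{L^2(B_{r_i})}\le Ca_ir_i^2\sum_l10^{-3|i-l|}\|\Phi\|_l .
\end{equation}
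The analogous bound holds with supremum norms.

By \eqref{affine}, $|F_l|\le Cg_la_lr_l$ when $I'=I$. Hence $Z=Z_i^{\mu_i}+O(g_i^*r_i)$ on $Q_i$. Insert this in the exact identity
\begin{equation}\label{jump}
\alpha_{i+1}-\alpha_i=-\frac1{2\pi}\int_{\mathcal A_i}z^{-2}\,dZ_\sharp\omega ,
\end{equation}
and use \eqref{increment}, (a), and $|\beta_{i+1}-\beta_i|\le C\tau^{0.05}\kappa_i$. This gives \eqref{C0}.
\end{proof}

We now compare two \emph{states}, each given by a solution, a choice of curves, and a time. Quantities of the second carry a tilde. Let $d_i=|\mu_i-\tilde\mu_i|/v_i$. Let $I'$ be the first index with $d_i\ge1/10$, or $I$ if there is none.

By the continuity equation, the densities of layer $i$ in the respective normalized coordinates differ by $\div M_i$, where $M_i$ is a difference of time integrals of density times velocity. Put $\Sigma_I=1$ and, for $i<I$,
\[
\Sigma_i=\|M_i\|_\infty+\frac{|(\beta_{i+1}-\beta_i)-(\tilde\beta_{i+1}-\tilde\beta_i)|}{a_i}+\tau(i)^{0.08}.
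\]
The first two terms are at most $TV_i$, again after increasing $C$. For two times $t,t'$ of one solution, with the same curves, they are at most $|t-t'|V_i$. In that case, for outer $i$, we count a packet of depth $i$ as part of the layer and \emph{omit the third term}.

\begin{lemma}\label{diff}
Let $\Phi=F-\tilde F$. For $i<I'$,
\[
\epsilon_i:=\frac{\|\Phi-\alpha_i[\Phi]z\|_{L^2(B_{r_i})}}{a_ir_i^2}\le C(g_i^*d_i+\Sigma_i^*).
\]
If also $i\ge1$, then
\begin{equation}\label{C1}
\big|\mu_{i+1}-\tilde\mu_{i+1}-\Psi_i(\mu_i)+\Psi_i(\tilde\mu_i)\big|\le Cv_i\big(g_i\sqrt{g_i^*}\,d_i+g_i\Sigma_i^*+\Sigma_i\big).
\end{equation}
\end{lemma}

\begin{proof}
Use the radii of the first state for both. This does not change $\tilde\mu_i$ for outer $i$, and changes it by $O(v_i\Sigma_i)$ otherwise. Let $w,\tilde w$ be the two densities of layer $i$ as functions of $(x,\hat y)$, and rescale $M_i=(M^1,M^2)$ to these variables. Let $Y,\tilde Y$ be the two coordinates $\hat y$, as functions of $z$. The chain rule, justified by mollifying $w,\tilde w,M_i$, gives
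\begin{equation}\label{G}
\begin{gathered}
w(x,Y)Y_q-\tilde w(x,\tilde Y)\tilde Y_q=\div G,\\
G=\big(M^1Y_q,\ M^2-M^1Y_x+\bar w\,(Y-\tilde Y)\big).
\end{gathered}
\end{equation}
Here $M_i$ is evaluated at $(x,Y)$, and $\bar w$ is the mean of $\tilde w(x,\cdot)$ between $\tilde Y$ and $Y$. The field $G$ is supported inside $\mathcal A_i$.

The Cauchy transform of $\div G$ is bounded in $L^2$ by $C\|G\|_{L^2}$. Together with \eqref{affine}, which also bounds the packets not counted in the layer, this gives
\[
\|\Phi\|_i\le C\big(g_i(d_i+\epsilon_i)+\Sigma_i\big).
\]
The supremum bounds give $\|\Phi\|_{I'}\le C(g_{I'}^*d_{I'}+\Sigma_{I'})$. Insert these in \eqref{expansion} and absorb the terms $g_l\epsilon_l$:
\[
\epsilon_i\le C\sum_l10^{-2|i-l|}(g_l^*d_l+\Sigma_l).
\]
By \eqref{jump}, $|d_{l+1}-d_l|\le C(\e d_l+\epsilon_l+\Sigma_l)$. Summing between $i$ and $l$ gives $d_i^*\le d_i+C\e d_i^*+C\Sigma_i^*$, the suprema being over $l\le I'$. The bound on $\epsilon_i$ follows.

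For \eqref{C1}, integrate $G$ against $\nabla z^{-2}$. Suppose we drop $M_i$, replace $\tilde w$ by $g_i\Omega_i$, and replace $Y,\tilde Y$ by their linear parts. We then get exactly the difference of the two expressions \eqref{increment}.

It remains to bound the resulting change in $\bar w$. It is $O(g_ig_i^*/|\mu_i|)$ pointwise, because $a_ir_i$ is comparable to $h_i/|\mu_i|$. If $|\mu_i|\le\sqrt{g_i^*}$, use instead that the integrands defining $\bar w$ are $O(g_i)$ and are supported in a strip of width $C\sqrt{g_i^*}\,r_i$. In both cases the change has mean $O(g_i\sqrt{g_i^*})$ on $\mathcal A_i$. All other errors are $O(g_i\epsilon_i+g_i^2d_i+\Sigma_i)$ in normalized units. Passing from $1/\mu$ to $\mu$ by \eqref{C0} proves \eqref{C1}.
\end{proof}

Over a realization of amplitude $g$, the sum $\sum g_i\sqrt{g_i^*}$ tends to $0$ with $g$, whatever the neighbouring amplitudes are. So our amplitudes can be chosen to have two consequences. First, the values $\mu^k$ of an orbit at the entrances of blocks form a $\nu$-orbit. Second, as long as $d_i<1/10$,
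\begin{equation}\label{block}
\big|\mu^{k+1}-\tilde\mu^{k+1}-\mathsf B_k(\mu^k)+\mathsf B_k(\tilde\mu^k)\big|\le C\nu|\mu^k-\tilde\mu^k|+C_Nv^k\max\Sigma_i^* ,
\end{equation}
where the maximum is over the block.

We say that an orbit \emph{follows the saddle} up to a block if it entered all earlier blocks in $\mathcal Q$. For blocks $\mathsf T$ we allow $B_{3\delta}(1)$ instead. A pair of times $t'<t$ is \emph{resolved} if $t-t'\ge\tau^{1.01}$.

\begin{lemma}\label{growth}
Let $t'<t$ be resolved, and suppose both orbits follow the saddle up to a block of stage $l\le n+2$. Then $\zeta=(\mu^k(t)-\mu^k(t'))/(t-t')$ satisfies there
\[
|\Im\zeta|\le-\Re\zeta,\qquad|\zeta|=\tau_l^{-1+o(1)},
\]
where $o(1)\to0$ as $l\to\infty$.
\end{lemma}

\begin{proof}
As $n_0\to\infty$, the velocity on $[0,T]$ converges uniformly to that of $\bar\psi$. On layer $0$, in normalized complex notation, the latter is $-2\ii g_0\bar\partial\phi+O(g_0^2)$. On the boxes of the first half of the prefix it is $O(g_p)$, so there $\Sigma_i\le Cg_p^2(t-t')$. Also $\Sigma_0^*\le Cg_0^2(t-t')$, and $\alpha_0$ varies only through $\mathcal R$. From \eqref{jump}, \eqref{G} and Lemma \ref{diff},
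\[
\frac{\alpha_1(t)-\alpha_1(t')}{t-t'}=\frac{g_0^2}\pi\int\frac{-2\ii\,\bar\partial\phi\,\Delta\phi}{z^3}+O(g_0^3)=c_*g_0^2+O(g_0^3).
\]
So $\zeta$ starts well inside the cone.

Each saddle block maps the cone strictly into itself and expands it; near $\mathcal Q$ we have $\mathsf C=\mathsf T^\eta$ and $\mathsf F=Id$. We check inductively that the source terms are negligible compared with $|\zeta|$, after division by $t-t'$. In the first half of the prefix they are $O(g_p)$ per block. Afterwards they are at most $C_NV_i$. Meanwhile $|\zeta|$ has gained a factor $e^{k_0/2}$, and it grows at least like $\tau(i)^{-0.95}$. Since $V_i$ depends polynomially on $k_0$, a large $k_0$ suffices. At inner depths there is the extra term $\tau^{0.07-1.01}$, but there $|\zeta|\ge\tau^{-1+4\e}$. Towards outer depths this term, and that of $\Sigma_I$, decay faster than $|\zeta|$.

Finally, the distance of the orbits from $1$ increases geometrically, so the nonlinear corrections to the multipliers contribute a factor $C_N$. Stage $l$ therefore multiplies $|\zeta|$ by $e^{(2+o(1))l^2}$.
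\end{proof}

\begin{proof}[Proof of Proposition \ref{conf}]
Lemma \ref{velocity} improves (a) to $TV_i\le\tau^{0.06}$. Lemma \ref{growth} with $t'=0$ improves the last bound in (b) to $\tau^{3\e/2}$. For $t<\tau^{1.01}$, use the same upper bounds with $\tau^{1.01}$ in place of $t$. At inner depths, (T) and (C) give $|\mu_i|\le8$. By \eqref{C0}, $s_i/v_i$ changes by at most $C$ per step, which improves the remaining bound.
\end{proof}

Two consequences will be used repeatedly. By \eqref{holder}, $q/L_i$ is bounded and $\frac12$-H\"older continuous on $Q_i$, in normalized coordinates, with constant $n^C$. Next, by (C) and \eqref{block}, an inner stage $l$ multiplies small distances $d_i\le\tau^\e$ by at most $e^{Cl^2}$, up to sources. Hence
\begin{equation}\label{sens}
\text{the inner depths together amplify small distances by a factor}\ \la1 .
\end{equation}
For $i\le i_{n+1}$, the contribution of $\Sigma_I$ to $\Sigma_i^*$ is at most $\tau^c$, with $c$ absolute.

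\begin{lemma}[Linearity in time]\label{linear}
Consider two solutions, possibly equal, whose data have the same packets of generations up to $n/2$. Let $\tau^{1.01}\le T'\le T$, and suppose that all their orbits for $t\le T'$ follow the saddle up to block $k$, of stage at most $n+2$. Let $\Gamma_k$ be the supremum of $|\Re\zeta|$ over both solutions and all resolved pairs in $[0,T']$. Then any two of these quotients $\zeta$ differ by at most $C_N(T'\Gamma_k)^c\,\Gamma_k$, with $c>0$ absolute.
\end{lemma}

\begin{proof}
Define $\Gamma_i$ similarly at each depth, using $|\zeta|$, and put $\varkappa_i=\min(1,T'\Gamma_i)$. Let $\Phi$ and $\dot\beta_i$ be the difference quotients of $F$ and $\beta_i$. Dividing \eqref{G} by $t-t'$ gives a linear equation for $\Phi$, in which $Y-\tilde Y$ becomes $\Im(\Phi-\ii\dot\beta_iz)$.

We claim that its normalized coefficients are within $C_N\varkappa_i^c$ of their values at time $0$. By Lemma \ref{diff} and interpolation with \eqref{affine}, this holds uniformly for $F-\ii\beta_iz$. By \eqref{holder} and \eqref{motion}, it then holds for the normalized velocity, and so for $(\dot\beta_{i+1}-\dot\beta_i)/\kappa_i$. Since the initial layer is Lipschitz, it holds for $\bar w$ and $M_i/(t-t')$. Caccioppoli's inequality for the difference of the equations \eqref{dbar} gives it for $\nabla Y$, in $L^2$ near the layer.

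For a packet of generation $l$ the same argument loses a factor $\tau_l^{-C}$. If this loss exceeds a small power of $1/\varkappa_i$, then the amplitude of the packet is itself at most $\varkappa_i^c$, and we bound its whole contribution directly. The same direct bound applies to packets not shared by the two data, and to the third term of $\Sigma_i$. The remaining coefficients at time $0$ agree for the two solutions.

Thus the difference of two quotients $\Phi$ solves the homogeneous linear equation, with sources $O(C_N\varkappa_i^c\Gamma_i)$. Apply \eqref{expansion} to it, stopping where an orbit first reaches distance $1/20$ from $\mu_i^0$. The last piece is $O(\Gamma_i)$, by Lemma \ref{diff} applied to each quotient. Repeat the proof of that lemma, with base $4$ in the starred weights. The difference $\Delta_k$ of two quotients $\zeta$ then satisfies
\[
|\Delta_{k+1}|\le(\|D\mathsf B_k(1)\|+C\nu)|\Delta_k|+C_N\varkappa_k^c\Gamma_k .
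\]
By the proof of Lemma \ref{growth}, $\Gamma_{k+1}\ge(\|D\mathsf B_k(1)\|-C\nu-C\varkappa_k)\Gamma_k$, and $\varkappa_k$ grows geometrically while it is small. Since $\nu\ll\eta$,
\[
|\Delta_k|/\Gamma_k\le C_N\sum_{l\le k}\varkappa_l^c(\varkappa_k/\varkappa_l)^{c/2}\le C_N\varkappa_k^c .\qedhere
\]
\end{proof}

Let $T_n$ be the first time at which $v=1-2\delta$ at the entrance of the fold of stage $n$. Set $T_{n_0-1}=\tau_{n_0}^{1-\e}$. A solution is \emph{regular up to level $n$} if (S$_l$) holds on $[0,T_{l-1}]$ for $n_0\le l\le n$. The next proposition shows inductively that these times exist and satisfy $T_{l-1}\le\tau_l^{1-\e}$.

\begin{proposition}[Pulses]\label{pulses}
Let the solution be regular up to level $n$. Then $T_n=\tau^{1+o(1)}$ and $T_{n+1}\le e^{-n^2}T_n$. There are decreasing times $\bar t_j$, $j_n\le j<j_{n+1}$, which cut $[0,T_n]$ into intervals of length at least $T_n/\log n$, and likewise for generation $n+1$. Put
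\[
t_j'=\bar t_j-e^{-n^2/2}T_n,\qquad t_j=\bar t_j+e^{-n^2/2}T_n ,
\]
and call $P_j=[t_j',t_j]$ a \emph{pulse} and $I_j=[t_{j+1},t_j']$ a \emph{rest}. For $j$ of generation $n$ and $i_n\le i\le i_{n+1}$:
\begin{enumerate}
\item[(i)] $a_i\la\kappa_{(n)}$ on $[0,T_n]$, and $a_i\approx\kappa_{(n)}$ on $I_j$;
\item[(ii)] on $I_j$, outside a set of measure $e^{-n^2}T_n$,
\[
cn^{-2}\le v_i\kappa_{(n)}/\kappa_i\le|\mu_i|\kappa_{(n)}/\kappa_i\le C ;
\]
\item[(iii)] $|\mu_i-1|\le1/10$ on a subinterval of $P_j$ of length $\ga\tau$.
\end{enumerate}
These properties persist if the endpoints of a pulse are moved by a small fraction of its length.
\end{proposition}

\begin{proof}
By Lemma \ref{growth}, an orbit can stop following the saddle only on the side $v<1$. By (T) and (C), if it does so after one fold it has $v<1-2\delta$ at the next one, and an orbit that misses $B_\delta(1)$ at a fold on this side never returns. So, by continuity in $t$, the orbits for $t\le T_n$ follow the saddle up to the fold of stage $n$. Lemma \ref{growth} gives the size of $T_n$.

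Apply Lemma \ref{linear} with $T'=T_n$. All quotients agree within a factor $2$ until $T_n\Gamma_k$ reaches $1/C_N$, and then at most $C_N$ blocks remain. Hence, at the entrance of the fold, $|\zeta|$ lies between $1/(C_NT_n)$ and $C_N/T_n$ for all resolved pairs. After the $k_N$ fine saddles, the curve $t\mapsto\mu(t)$ and its resolved chords are as close to the real axis as we wish.

So after the fold the curve meets the strip $\{|v-1|\le\delta/7\}$ in an initial piece and in $K$ crossings. These are separated in time by $T_n/C_N$, and their chords lie in the unstable cone. Suppose two times of one piece stay in the strip for $n^2-C$ coarse saddles. By expansion, they differ by at most $e^{-n^2}T_n$. This also bounds $T_{n+1}$. By (T), every other orbit \emph{falls} in stage $n$, meaning that $v\le1/2$ when the contractions begin.

Each saddle or contraction maps a curve crossing $\{|v-1|\le\delta/8\}$ near $1$ to a curve crossing it again, and contracts $s$. Nested intervals give a time $\bar t_j$ in each crossing whose orbit remains in $\mathcal Q$, at block entrances, from the contractions of stage $n$ up to depth $I$. Lemma \ref{growth} and \eqref{sens} then give (iii). The same discussion applies to stage $n+1$.

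After a fall, the contractions act as $\mu\mapsto\mu/e+O(\nu v^2)$, and the later blocks add only $O(C_Nv^2)$. With (T), this gives (ii). The exceptional times of a rest lie in the initial piece, after the last pulse of generation $n+1$. Those before $T_{n+1}$ fall in stage $n+1$ by the above. Those after $T_{n+1}$ pass below the support of that fold, by the cone condition, and so fall too. This gives the lower bound in (i). The upper bound follows from \eqref{C0}, since $|\kappa_i/\mu_i|$ grows by at most $C\kappa_i$ per step, up to a negligible relative error.
\end{proof}

\begin{proposition}[Stability of the pulses]\label{matching}
There is an absolute $c_0>0$ with the following property. Let two solutions be regular up to level $n$ and share the packets of generations up to $n/2$. The choices of curves are arbitrary. For $t\le2T_n$ and $i\le i_{n+1}$ we have $d_i\le\tau^{c_0}$. For $i_n\le i\le i_{n+1}$, the functions $q/L_i$ of the normalized coordinates differ by at most $\tau^{c_0}$. The times $T_n$ and $\bar t_j$ differ by at most $Ce^{-n^2}T_n$.
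\end{proposition}

\begin{proof}
Take the first block with $\tau(i)\le\tau^{0.99}$. Up to it, $d_i\la\tau^{0.01}$. At its entrance, Lemma \ref{linear} with $t'=0$ gives $d_i\la\tau^{0.01(1+c)}$; for unresolved $t$ this is immediate. From there on use \eqref{block}. We have $\Sigma_i^*\le\tau^{0.05}$, apart from the contribution of $\Sigma_I$. The remaining outer blocks amplify by $\la\tau^{-0.01}$, and the inner ones by $\la1$. This bounds $d_i$.

Lemma \ref{diff}, interpolation and \eqref{holder} give the claim on $q$. The bound on $T_n$ follows from the lower bound on $|\zeta|$. Finally, the time $\bar t_j$ of one solution stays in the strip, in the corresponding crossing, for the other.
\end{proof}

\section{The wave packets}\label{s:packets}

We prove Theorem \ref{main} by contradiction, and assume from now on:
\begin{enumerate}
\item[(U)] every datum as in Theorem \ref{main} has only one weak solution on $[0,T_*]$.
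\end{enumerate}
By Theorem \ref{known}, solutions and flows then depend continuously on such data. We take $n_0$ so large that $T_{n_0-1}<T_*$.

\subsection{Construction}
For a regular solution put $\Theta(t,H)=\int_0^tq(t',0,H)\,dt'$. By convexity, $\Theta(t,H)-\Theta(t,H')$ is nondecreasing in $t$ when $H>H'$.

Let $j$ be of generation $n$. By Proposition \ref{conf} and the H\"older continuity of $q$, an integral curve starting at $(x_0,y_0)$, with $|x_0|\le2\tau^{0.9}L$ and $|y_0|\le2h$, satisfies
\begin{equation}\label{drift}
x(t)=x_0+\Theta(t,y_0)+O(\tau^{1.02}L),\qquad t\le T_n .
\end{equation}
For $0\le H'<H\le2h$ with $H-H'\ge\theta h$, each pulse of generation $n$ or $n+1$ increases $\Theta(\cdot,H)-\Theta(\cdot,H')$ by $\approx\tau(H-H')/\kappa$. This follows from \eqref{holder} and the argument for Proposition \ref{pulses}(iii). During a rest, $\Theta(\cdot,H)$ changes by at most $\tau^2L$.

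Let $\Delta_l(t)=\Theta(t,H_l)-\Theta(t,H_{l+1})$. Let $l(j)$ be the first $l$ with $L_{i(l+1)}\le\tau^{1/2}L$. With $\mu=\mu_{i(j)}(t)$, set
\[
\mathcal S(t)=\frac{\Theta(t,h+\theta h)-\Theta(t,h)}{\theta h},\qquad\zeta_j(t)=\frac{\bar\mu\,(H_j-H_{j+1})}\kappa .
\]
The \emph{parameters} of packet $j$ measured in this solution are $t_j$ and
\begin{gather*}
S_j^-=\mathcal S(t_{j+1}),\qquad S_j=\mathcal S(t_j)-S_j^-,\\
x_j^0=-\sum_{l=j}^{l(j)}\Delta_l(t_{l+1}),\qquad A_j=\Big|\int_{I_j}e^{-\zeta_j/\lambda_{j+1}}dt\Big| .
\end{gather*}
They make sense whether or not the packet is present. We have $S_j^-\approx S_j\approx\tau/\kappa$ and, by Proposition \ref{pulses}(ii), $T_n/n\le A_j\le T_n$.

We allow the following \emph{tolerances}: $e^{-3n^2/4}T_n$ for $t_j$, $\theta^2\tau/\kappa$ for $S_j^-$ and $S_j$, $\theta^2\tau L$ for $x_j^0$, and $e^{-n^2/3}T_n$ for $A_j$. By Proposition \ref{matching}, two regular solutions sharing the packets of index less than $j$ give parameters that agree within a small fraction of these tolerances.

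Let $\Lambda$ be the first zero of the Bessel function $J_0$, so that
\begin{equation}\label{bessel}
\int_0^{2\pi}e^{\ii\Lambda\sin s}\,ds=0 .
\end{equation}
Fix $\chi\in C_c^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$ and $\int\chi=3$. Given parameters, set
\begin{equation}\label{width}
W_{j+1}=\frac{3A_jS_jm_{j+1}}{8\Lambda\lambda_j},\qquad W_1=\theta\tau L,\qquad\gamma_j=\frac{m_jS_j}{W_jW_{j+1}} .
\end{equation}
Then $W_j\approx\theta\tau L$ and $\gamma_j\approx\tau^{0.1}$. Put
\[
u=x-x_j^0+S_j^-(y-h),\qquad u'=u+S_j(y-h),\qquad\chi_j=\chi\Big(\frac{4u}{W_{j+1}}\Big)\chi\Big(\frac{u'}{W_j}\Big).
\]
Let $\mathcal V_j$ be the set of $\vartheta\in C^\infty(\R^2)$ with $\vartheta(0)=0$ and $|\nabla^k\vartheta|\le C_k\theta^{1/4}$ for $k\ge1$. Here the $C_k$ are the constants produced by a fixed mollification of a $1$-Lipschitz function. This set is convex and compact in $C^\infty_{\rm loc}$. For $\vartheta_j\in\mathcal V_j$ define
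\[
\phi_j=\frac{u'}{\lambda_j}+\vartheta_j\Big(\frac u{\lambda_j},\frac{u'}{\lambda_j}\Big),\qquad\varphi_j=-\frac{\gamma_j\lambda_j^2}{\bar\psi_{yy}}\,\chi_j\cos\phi_j .
\]
Since $\kappa S_j\approx\tau$, the leading term of $\omega_j$ is $\bar\psi_{yy}\partial_x^2\varphi_j$. Hence
\begin{equation}\label{packet}
\omega_j=\gamma_j\chi_j\cos\phi_j+O(\theta^{1/4}\gamma_j),\qquad\|\omega_j\|_{L^1}\le Cm_j ,
\end{equation}
and the conditions of Definition \ref{adm} hold.

\begin{lemma}\label{family}
The parameters of packet $j$ can be chosen as continuous functions of $(\vartheta_1,\dots,\vartheta_{j-1})$ so that the following holds. For each $k$, the solution $\rho^k$ with packets $1,\dots,k$ is regular at all levels, and the chosen parameters of these packets are within tolerance of those measured in $\rho^k$.
\end{lemma}

\begin{proof}
The solution $\rho^0$ is regular, since (S$_n$) is void. Suppose $\rho^{k-1}$ has been constructed, and measure the parameters of packet $k$ in it. Let the phases converge. By (U) the solutions converge. Along a subsequence so do the chosen curves, and hence each $\mu_i$ and $\Theta$. Proposition \ref{matching}, which allows different choices of curves, shows that the measured parameters are locally constant up to a small fraction of the tolerance. A partition of unity gives a continuous choice.

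We prove the regularity of $\rho^k$ by induction on the level $n$. If $D_j\ge L_I$, the index $l(j)+1$ has generation at most $n-3$. So Proposition \ref{matching} already applies to the parameters of packet $j$. By \eqref{drift}, in the units of its own generation, this packet stays within $\theta^{0.4}\tau L\ll D_j$ of the abscissa
\[
x_j(t):=x_j^0+\Theta(t,H_j)=\sum_{l=j}^{l(j)}\big(\Delta_l(t)-\Delta_l(t_{l+1})\big)+o(D_j).
\]
For $t\le T_{n-1}$ all terms of the sum are nonpositive. The first is below $-4D_j$, because the pulse $P_{j+1}$ is still to come. This proves (S$_n$).
\end{proof}

Up to tolerances, $x_j-x_{j+1}=\Delta_j(t)-\Delta_j(t_{j+1})$. So packet $j$ lies above packet $j+1$ during $I_j$. By the same monotonicity,
\begin{equation}\label{apart}
x_j(t)\le x_l(t)-3D_j\qquad\text{if }l>j\text{ and }t\le\min(t_{j+1}',t_{l-1}').
\end{equation}

\subsection{Transmission}
Fix one of the solutions $\rho^k$. Let $x(t)$ be the first component of its flow, as a function of the initial point. Let $\mathfrak n_j=x(t_j)_\sharp\omega_j$. For a signed measure on $\R$, put
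\[
[\mathfrak n]_j=\sup\Big\{\int\varphi\,d\mathfrak n:\ |\varphi|\le1,\ \operatorname{Lip}\varphi\le1/\lambda_j\Big\}.
\]
Packet $j$ is \emph{off with error $\mathcal E$} if $[\mathfrak n_j]_j\le\mathcal Em_j$. An absent packet is off with error $0$. It is \emph{on with error $\mathcal E$} if, for some constant $c$,
\[
\Big[\mathfrak n_j-\frac{3m_j}{4W_j}\,\chi\Big(\frac{x-x_j(t_j)}{W_j}\Big)\cos\Big(\frac x{\lambda_j}+c\Big)dx\Big]_j\le\mathcal Em_j .
\]
Let $\Pi=\{|u|\le\frac34W_{j+1},\ |u'|\le3W_j\}$, and let $\Delta$ denote the increment between two points. We say that $\vartheta_j$ is \emph{tuned} to the solution if it minimizes, over $\vartheta\in\mathcal V_j$ and with the flow held fixed, the convex functional
\begin{equation}\label{tuning}
\int_\Pi\int_\Pi\Big|\Delta\Big(\frac{x(t_j)-u'}{\lambda_j}-\vartheta\Big(\frac u{\lambda_j},\frac{u'}{\lambda_j}\Big)\Big)\Big| .
\end{equation}

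\begin{proposition}\label{gate}
Let $j\le k$ be of generation $n$, and let $\mathcal E'=n^C\mathcal E+e^{-n^{3/2}}$.
\begin{enumerate}
\item[(i)] If packet $j+1$ is on with error $\mathcal E$, then packet $j$ is off with error $\mathcal E'$.
\item[(ii)] If packet $j+1$ is off with error $\mathcal E$ and $\vartheta_j$ is tuned, then packet $j$ is on with error $\mathcal E'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We work on $[0,t_j]$ at depth $i=i(j)$. We drop this index, and write $y$ for $\hat y$ and $\lambda$ for $\lambda_j$. By Proposition \ref{pulses}(i), $h/a\ga\lambda$ always, and $h/a\approx\lambda$ during the rests of generation $n$.

\smallskip\emph{Step 1: The field near the packet.}
Let
\[
\mathcal U=\{|x-x_j(t)|\le\theta^{0.9}\tau L,\ |y-h|\le\theta^{0.9}h\},
\]
let $z_0$ be the image of its centre, and put $\varrho=\theta^{0.11}\max(\tau L,h/a)$. By \eqref{holder}, $Z(\mathcal U)\subset B_{\theta^{0.7}\varrho}(z_0)$. For the same reason, every piece of $\omega$ other than packet $j$ is mapped to distance at least $\theta^{0.11}h/a$ from $Z(\mathcal U)$.

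Call \emph{near} the packets of index at least $j-1$ and the layers with $L_l<\tau^{0.7}L$. Let $E$ be the sum of their Cauchy transforms. These layers lie in $Q_I$, so Lemma \ref{xray} gives $|E|\le\tau^{0.009}h$. The other pieces have horizontal distance at least $D_j$ from $\mathcal U$. For packets this is \eqref{apart}; for layers it follows from Proposition \ref{conf} and the bound $|\dot x|\le n^CL$ in $Q_i$. Thus $F-E$ is holomorphic in $B_\varrho(z_0)$.

Let $\alpha^\circ=\alpha(B_\varrho(z_0))$ and $a^\circ=\Re\alpha^\circ\approx a$. We claim that for $z\in Z(\mathcal U)$ and $|z'-z_0|\le\theta^{0.7}\varrho$,
\begin{equation}\label{local}
|\Delta F-\alpha^\circ\Delta z|\le\theta^{0.6}a\,(|\Delta z|+\tau^{10}L).
\end{equation}
For $F-E$, the derivative at $z_0$ is $\alpha^\circ+O(\sup|E|/\varrho)$, and the second derivative is $\la a/\varrho$ by \eqref{affine}. The field of the near pieces other than packet $j$ is holomorphic on a disc of radius $\theta^{0.11}h/a$ about $z$, so its increment is at most $C\tau^{0.009}\theta^{-0.11}a|\Delta z|$. For packet $j$, put $r=|\Delta z|+\tau^{10}L$ and decompose dyadically about $z$. The increment is at most $C\gamma_jr\sum_la(B_{2^lr}(z))\la\gamma_jar$, the sum being over $2^lr\le r_i$. This proves \eqref{local}.

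\smallskip\emph{Step 2: Relative motion.}
Let $w=-\Re(\mu E\circ Z/v)$ and $S(t)=\int_0^tdt'/a^\circ$. By \eqref{V}, the derivative of $F-E-\alpha_iz$ is $O(V_ih/\varrho)$ near $z_0$. With \eqref{local} and \eqref{motion}, two trajectories in $\mathcal U$ therefore satisfy
\begin{equation}\label{pair}
\begin{aligned}
\Delta\dot x&=\Delta y/a^\circ+O\big(\theta^{1/2}|\Delta y|/\kappa+\tau^{-C\e}|\Delta x|+\tau^9L\big),\\
\Delta\dot y&=\Delta w+O\big(\tau^{-0.94}(\kappa|\Delta x|/\tau+|\Delta y|)+\tau^7h\big).
\end{aligned}
\end{equation}
Applying \eqref{local} at heights $h$ and $h+\theta h$ gives $|S-\mathcal S|\le\theta^{0.4}S_j$.

Use the norm $\|(x,y)\|=(|x|+S_j|y|)/\lambda$. In it, \eqref{pair} is a shear of size $\la1$, forced by $w$, plus terms whose total effect has relative size $\la\theta^{1/2}$. By the supremum bound on $E$ and \eqref{drift}, trajectories from $2\Pi$ stay in $\mathcal U$. They follow the shear $S(t)$ about the centre, up to errors $\theta^{0.3}\min(W_j,W_{j+1})$ in $u$ and $u'$. The same holds backwards in time.

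In Step 4 we split $w=w^s+w^r$, where the \emph{signal} $w^s$ vanishes outside $I_j$. Along trajectories from $\Pi$, define
\begin{gather*}
\ell(t)=\frac{x+(S(t_j)-S(t))y}\lambda,\\
e(t)=\int_0^t\frac{S(t_j)-S}\lambda|w^r|+\theta^{1/5}\Big(1+\frac{S_j}\lambda\int_0^{t_j}|w|\Big).
\end{gather*}
Let $\bar e$ be the mean of $e$ over $\Pi$. For $t'\le t$ and any $t_0$,
\begin{equation}\label{phase}
\ell(t)-\ell(t')=\int_{t'}^t\frac{S(t_j)-S}\lambda\,w^s+b+O(e(t)),
\end{equation}
where $b$ is a $\theta^{1/3}$-Lipschitz function of the position at time $t_0$.

Indeed, let $b_0$ be the left side minus the integral. By \eqref{pair}, for any two positions $P,P'$ at time $t_0$,
\[
|b_0(P)-b_0(P')|\le\theta^{1/3}\|P-P'\|+e(P)+e(P').
\]
Then take $b(P)=\inf_{P'}\big(b_0(P')+e(P')+\theta^{1/3}\|P-P'\|\big)$.

Call a function \emph{slow} if it is $C\theta^{1/5}$-Lipschitz. The same argument applies to $\phi_j-\ell(0)$. So for $t_0\le t_{j+1}$ the density of packet $j$ at time $t_0$ is
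\begin{equation}\label{wave}
\gamma_j\tilde\chi\cos(\ell(t_0)+\text{slow})+\omega^r,\qquad\|\omega^r\|_{L^1}\le Cm_j\bar e(t_0),
\end{equation}
where $\tilde\chi$ is $\chi_j$ transported by the shear.

At time $t$, the sheared parallelogram has width at least $cW_{j+1}(S(t_j)-S(t))/S_j$, and also $\ga\theta\tau L$. The flow preserves area. Lemma \ref{xray}, with $r=h^{10}$, and \eqref{width} therefore show that
\begin{equation}\label{mass}
\text{a source of $L^1$ norm $m$ contributes at most }\ \frac{n^C}{T_n}\,\frac m{m_{j+1}}\ \text{ to }\frac{d\bar e}{dt},
\end{equation}
up to a negligible term. Here and below, \emph{negligible} means contributing $\la\theta^{1/5}$ to $\bar e$. This is much smaller than $R_n^{-K_n}R_{n+1}^{-2}$. The following are negligible:
\begin{enumerate}
\item[-] the second term of $e$, by Lemma \ref{xray};
\item[-] any field that is $\la\theta^{1/5}\gamma_j\theta h$;
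\item[-] the near layers, whose mass is at most $\tau^{1.4}Lh$;
\item[-] any near packet while its horizontal distance from $\mathcal U$ is at least $D_j$.
\end{enumerate}

\smallskip\emph{Step 3: The packet's own field.}
Let $t\le t_j'$. If $t$ lies in a rest of generation $n$, let $t_0$ be its left endpoint. Otherwise let $t_0=t$. We show that the first term of \eqref{wave}, transported to time $t$, has a negligible field.

Sources with $|\Delta y(t_0)|\le\theta^2h$ contribute $\la\gamma_j\theta^2h$, by Lemma \ref{xray}. For the others, \eqref{local} gives
\begin{equation}\label{kernel}
\Delta z(t)=(1+O(\theta^{1/2}))\,\mathcal L\big(\Delta x(t_0),\Delta y(t_0)\big).
\end{equation}
Here $\mathcal L$ is the real linear map determined by $\alpha^\circ(t)$, and $|\mathcal L(x,y)|\approx|x|+|y|/a$. To replace $t$ by $t_0$ we used \eqref{motion}: during a rest, $\Delta y$ changes by $O(\tau^{0.05}h)$ and $\Delta x$ by $O(\tau^{0.05})(|\Delta x|+h/a)$.

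The relative error in \eqref{kernel} is negligible, since $1/|\mathcal L|$ integrates in $x$ to a logarithm. For the main term, note that $\partial_y\ell(t_0)\ge S_j/(2\lambda)$. So the integral of the wave over any vertical segment is $\la\theta^{1/5}\gamma_j\theta h$. Integrating by parts in $y$ against $1/\mathcal L$, and then integrating in $x$, proves the claim.

By \eqref{mass}, packet $j$ therefore contributes at most $n^CR_n\bar e(t_0)/T_n$ to $d\bar e/dt$. In particular, a rest amplifies $\bar e$ by a factor $n^CR_n$ only.

\smallskip\emph{Step 4: The signal.}
During $I_j$, packet $j+1$ is mapped into $B_{\theta^{0.7}\varrho}(z_0)$, by Step 2 applied to it. Also $\alpha^\circ=\alpha_i+O(\theta a)$, by \eqref{V}. So \eqref{kernel} applies to it, with $\mathcal L=Z_i^\mu$, $t_0=t_{j+1}$, and $\Delta y$ replaced by $H_j-H_{j+1}$. Up to a negligible term, its contribution to $w$ is
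\begin{equation}\label{beam}
-\frac1{2\pi}\Re\int\frac{d\mathfrak n_{j+1}(x')}{x(t_{j+1})-x'+\ii\zeta_j(t)} .
\end{equation}
Outside the exceptional set of Proposition \ref{pulses}(ii), $\Re\zeta_j\ge n^{-4}\lambda_{j+1}$. Convolving this kernel with a function bounded by $1$ on a unit interval gives a function bounded by $n^C$, with Lipschitz constant $n^C/\lambda_{j+1}$. By duality, the error in $\mathfrak n_{j+1}$ contributes at most $n^C\mathcal E$ to $\bar e$. The exceptional times contribute at most $n^Ce^{-n^2}$, by \eqref{mass}.

If packet $j+1$ is off, put $w^s=0$. If it is on, then $x(t_{j+1})$ lies well inside the plateau of its cut-off. By residues, the main part of \eqref{beam} is, up to a negligible term,
\[
w^s=-\frac{3m_{j+1}}{8W_{j+1}}\Im\Big(e^{\ii(x(t_{j+1})/\lambda_{j+1}+c)}e^{-\zeta_j(t)/\lambda_{j+1}}\Big).
\]
By \eqref{width} and the tolerances, for some constant $c'$,
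\begin{equation}\label{kick}
\int_{I_j}\frac{S(t_j)-S}\lambda\,w^s=\Lambda\sin\Big(\frac{x(t_{j+1})}{\lambda_{j+1}}+c'\Big)+O(e^{-n^2/4}).
\end{equation}

\smallskip\emph{Step 5: The remainder.}
Let $j\le l<j_{n+1}$. By \eqref{apart}, during $I_l$ the only packets not yet accounted for have index at least $l+2$. They contribute at most $n^Cm_{l+2}/m_{j+1}$.

During $P_l$ with $l>j$, they have index at least $l$. During $P_j$ we apply \eqref{mass} to all near packets, including packet $j$. A pulse has length $O(e^{-n^2/2}T_n)$, so by \eqref{R} these contributions obey the same bound. For the same reason, Step 3 and Gronwall's lemma give an amplification of at most $2$ during a pulse. The interval $[0,t_{j_{n+1}}]$ is treated as a pulse of index $j_{n+1}$.

Hence $\bar e(t_{j_{n+1}})\le n^Cm_{j_{n+1}+2}/m_{j+1}$, and
\[
\bar e(t_l)\le n^C\Big(R_n\bar e(t_{l+1})+\frac{m_{l+2}}{m_{j+1}}+1_{\{l=j\}}\,\mathcal E\Big).
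\]
Since $R_n^{l-j}m_{l+2}/m_{j+1}=m_{l+2}/m_{l+1}$ for $l<j_{n+1}$, and the initial term carries the spare factor $e^{-n^2/2}$, iteration gives
\begin{equation}\label{noise}
\bar e(t_j)\le n^C\mathcal E+\frac{n^{CK_n}}{\min(R_n,R_{n+1})}\le n^C\mathcal E+e^{-2n^{3/2}} .
\end{equation}

\smallskip\emph{Step 6: Conclusion.}
In case (ii), use \eqref{phase} with $t'=t_0=0$ and $t=t_j$. Note that $\ell(t_j)=x(t_j)/\lambda$, and that $\ell(0)-u'/\lambda$ is $\theta^{1/3}$-Lipschitz. Mollifying gives a competitor in $\mathcal V_j$ for which \eqref{tuning} is at most $C|\Pi|^2\bar e(t_j)$. Since $\vartheta_j$ is tuned, $\phi_j=x(t_j)/\lambda+c$ up to a mean error $C\bar e(t_j)$. So at time $t_j$ the packet is $\gamma_j\tilde\chi\cos(x/\lambda+c)$, up to $Cm_j\bar e(t_j)$ in $L^1$. Integrating in $y$ proves (ii).

In case (i), use $\mathsf u=x(t_{j+1})$ and $\ell=\ell(t_{j+1})$ as coordinates; they have constant Jacobian. The density is given by \eqref{wave}. By \eqref{phase} and \eqref{kick},
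\[
x(t_j)/\lambda=\ell'+O\big(e(t_j)+e^{-n^2/4}\big),\qquad\ell':=\ell+\text{slow}+\Lambda\sin(\mathsf u/\lambda_{j+1}+c').
\]
A test function for $[\,\cdot\,]_j$ is $1/\lambda$-Lipschitz, so by \eqref{noise} we may replace $x(t_j)$ by $\lambda\ell'$. For fixed $\mathsf u$, the change of variable $\ell\mapsto\ell'$ has derivative $1+O(\theta^{1/5})$. Up to $O(\theta^{1/6}\gamma_j)$, it turns the density into
\[
\gamma_j\tilde\chi\cos\big(\ell'+\text{slow}-\Lambda\sin(\mathsf u/\lambda_{j+1}+c')\big),
\]
with a slowly varying cut-off. Since $\lambda_{j+1}\approx\lambda$, \eqref{bessel} shows that its mean over each period in $\mathsf u$ is $O(\theta^{1/6}\gamma_j)$. This proves (i).
\end{proof}

\section{Non-uniqueness}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (U), and fix $k\ge2$. For phases in $\mathcal V_1\times\dots\times\mathcal V_k$, Lemma \ref{family} gives two solutions, $\rho^k$ and $\rho^{k-1}$. Assign packet $j$ to $\rho^k$ if $k-j$ is even, and to $\rho^{k-1}$ otherwise.

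To each choice of phases, associate the product over $j$ of the sets of minimizers of \eqref{tuning}, each computed in the solution to which $j$ is assigned. These sets are nonempty and convex. The functionals involve only increments of the flow, so they do not depend on the chosen curves. By (U) and Theorem \ref{known}(iii) they are jointly continuous, so the correspondence has closed graph. Such a correspondence on a compact convex subset of a locally convex space has a fixed point \cite{Gl}. Thus we may assume that each phase is tuned to its assigned solution.

In each of the two solutions, the packet after the last one is absent, hence off with error $0$. Apply Proposition \ref{gate} downwards in $j$. Every packet is on in its assigned solution and off in the other. Since $K_n\le\log n$, the error for packet $1$ is at most
\[
\sum_{n\ge n_0}\exp\big(Cn\log^2n-n^{3/2}\big)\le\frac1{10},
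\]
uniformly in $k$. Testing with the cosine, we find $[\mathfrak n_1]_1\ge m_1/2$ in one solution, while $[\mathfrak n_1]_1\le m_1/10$ in the other.

Let $k\to\infty$. For each $j$, the parameters and the phase range in compact sets, so along a subsequence every packet converges smoothly. The packets have disjoint supports accumulating only at the origin, and their amplitudes tend to $0$. Hence the data of $\rho^k$ and $\rho^{k-1}$ converge uniformly to the same density, which is as in the statement.

By (U) and Theorem \ref{known}, the two sequences of flows have the same limit. The norm $[\,\cdot\,]_1$ is invariant under translations, so the two values of $[\mathfrak n_1]_1$ have the same limit too. This is a contradiction, and (U) is false.

Finally, different densities have different gradients $\nabla\psi_t$, and hence different gradients $\nabla p_t$. The assertion on \eqref{SG} follows from Theorem \ref{known}(iv).
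\end{proof}

\section{Open problems}\label{s:open}

The amplitudes of our layers decay extremely slowly, so the modulus of continuity of $\rho_0$ is far from the H\"older class of \cite{Lo}. It would be interesting to know whether the Dini condition is the exact threshold for short-time uniqueness.

Our argument also leaves open whether smooth solutions on $\T^2$ can lose regularity in finite time. The layers are present in the datum, and we do not know whether the evolution can create them.

\appendix
\section{Proof of Lemma \ref{approx}}

Let $\mathcal H_k=\Re(s+\ii v)^k$. Its Hamiltonian field is a nonzero real multiple of $v^2(\ii\bar\mu)^{k-1}$. Take $\Omega(x,y)=b(x)\partial_y^{k-1}b_1(y)$, where $\int b=0$, $\int bx^{-k-1}\ne0$, and $b_1$ approximates a Dirac mass. This shows that $X_{\mathcal H_k}$ is a $C^2$ limit, up to the boundary, of multiples of fields $X_\Omega$. The same holds for linear combinations. These include $v^2(\bar\mu^2-1)$, and they span the tangent plane near $1$.

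Commutators of Hamiltonian fields correspond, up to sign, to the bracket $\{A,B\}=v^2(A_sB_v-A_vB_s)$. We have
\[
\{s,v^ks^l\}=kv^{k+1}s^l,\qquad\{s,\mathcal H_{l+2}\}=-(l+2)(l+1)v^3s^l+\cdots,
\]
where the omitted monomials are divisible by $v^5$ and have lower degree in $s$. By induction on $l$, the Lie algebra generated by the $\mathcal H_k$ contains every polynomial divisible by $v^3$.

Let $\mathcal H_v=0$ on $\{v=0\}$. Approximate $\mathcal H$ by a polynomial with the same property, and subtract a constant and a combination of the $\mathcal H_k$. What remains is divisible by $v^2$. Cutting it off in $\{v\le r\}$ changes its field by $O(r)$ in $C^2$, and leaves $v^3$ times a smooth function. So $X_{\mathcal H}$ is a $C^2$ limit of fields in the Lie algebra.

Freeze time on short intervals, and apply the product formulas for sums and commutators of flows. This approximates the flow of the block in $C^2$, including at intermediate times, by concatenations of the required kind. Every map involved is a dilation plus a term vanishing to second order on $\{v=0\}$, and the total dilations agree. So $C^2$ closeness gives the weighted estimate. Two further short flows, with independent directions at $1$, restore $\mathsf B'(1)=1$.\qed

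\end{document}
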